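\documentclass{amsart}
\usepackage[left=3.3cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\disp}{\operatorname{disp}}
\newcommand{\dist}{\operatorname{d}}

\begin{document}

\title{Finiteness of attractors of complex polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex polynomial has finitely many measure-theoretic attractors. More precisely, almost every orbit in the Julia set either lands on a recurrent point, or its limit set is a union of limit sets of recurrent critical points. For an arbitrary rational function, we show that every attractor in the Julia set contains a recurrent critical point. No assumption is made on rotation numbers, renormalisability, or local connectivity.
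\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a rational function of degree $d\geq 2$ with Julia set $J(f)$, and let $\omega(z)$ denote the set of accumulation points of the orbit of $z$. We call $z$ \textit{eventually recurrent} if its orbit meets $\omega(z)$. In the spirit of Milnor \cite{Mil85}, we call a compact set $A$ an \textit{attractor} if the set of points $z$ which satisfy $\omega(z)=A$ and are not eventually recurrent has positive area.

Outside $J(f)$ the attractors are well understood. By the work of Fatou and Sullivan \cite{Sul85}, they are the attracting and parabolic cycles, and each of them attracts a critical point. However, $J(f)$ may have positive area \cite{BC12,AL22}, and may contain attractors. For $P_\alpha(z)=e^{2\pi i\alpha}z+z^2$ with $\alpha$ of high type, Cheraghi \cite{Che13,Che19} proved that almost every point of the Julia set has the post-critical set $\Lambda(P_\alpha)$ as its limit set. These \textit{irrationally indifferent attractors} can be wild. Cheraghi, DeZotti and Yang \cite{CDY} showed that they have Hausdorff dimension two whenever $\alpha$ is in addition non-Herman. Both results rest on near-parabolic renormalisation.

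Much less is known for general maps; see the problem list \cite{Lyu92}. Lyubich \cite{Lyu83} proved that almost every orbit in $J(f)$ is either dense in the sphere or converges to the post-critical set. Blokh, Mayer and Oversteegen \cite{BMO99} showed that only the recurrent critical points matter here. This places $\omega(z)$ inside the post-critical set, which may have a continuum of closed invariant subsets, as $\Lambda(P_\alpha)$ does for Cremer maps. It leaves open whether there are finitely many attractors, and whether they contain critical points.

For smooth interval maps, finiteness goes back to Blokh and Lyubich, see \cite{BL91,vSV04}. The real theory uses that invariant compact sets without critical points and non-repelling cycles are hyperbolic. In the complex setting this fails, for instance on the boundary of a Siegel disk without critical points. Blokh and Misiurewicz \cite{BM02} identified the typical limit sets under restrictions on the critical orbits. Here we treat all polynomials.

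\begin{thm}\label{thm:poly}
Let $f$ be a polynomial of degree $d\geq 2$. For almost every $z\in J(f)$, either $z$ is eventually recurrent, or
\[\omega(z)=\bigcup \{\omega(c) \mid c \text{ is a recurrent critical point in } \omega(z)\}.\]
\end{thm}

Counting the subsets of the finite critical points, and the attractor $\{\infty\}$, we obtain the following.

\begin{cor}
A polynomial of degree $d\geq 2$ has at most $2^{d-1}$ attractors.
\end{cor}

For rational functions we prove a counterpart of Fatou's theorem.

\begin{thm}\label{thm:rat}
Let $f$ be a rational function of degree $d\geq 2$. For almost every $z\in J(f)$, either $z$ is eventually recurrent, or $\omega(z)$ contains a recurrent critical point. In particular, $f$ has at most $2d-2$ pairwise disjoint attractors.
\end{thm}

Lim \cite{Lim1} recently proved that $\Lambda(P_\alpha)$ has zero area for every $\alpha$. By \cite{Lyu83}, the eventually recurrent points of $J(P_\alpha)$ then have zero area. Thus Theorem~\ref{thm:poly} removes the arithmetic condition from Cheraghi's description of the typical limit set.

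\begin{cor}
For every irrational $\alpha$ and almost every $z\in J(P_\alpha)$, $\omega(z)=\Lambda(P_\alpha)$.
\end{cor}

We do not know whether one critical point suffices in Theorem~\ref{thm:poly}, nor whether that theorem holds for rational functions. We also say nothing about the area of the eventually recurrent points.

The proofs use no renormalisation. In Section~\ref{sec:pull} we show that a disk pulls back univalently along an orbit which has rarely visited it. The alternative is that the orbit \textit{creeps}, always landing close to its own past. In Sections~\ref{sec:dist} and \ref{sec:creep} we prove that $f$ is injective and almost isometric near creeping orbits. Theorems~\ref{thm:rat} and \ref{thm:poly} are proved in Sections~\ref{sec:rat} and \ref{sec:poly}. Working in the complement of a large invariant set of periodic points is inspired by the hyperbolic area method of Ye \cite{Ye}. Puncturing the sphere along an orbit in order to control derivatives appears in \cite{LPS16}. We also use the following result, which goes back to \cite{Sul85}.

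\begin{thm}[{\cite[Theorem A]{Lim2}}]\label{thm:lim}
If a rational function $f$ is injective on a measurable set $E\subset J(f)$ with $f(E)\subset E$, then almost every point of $E$ is recurrent.
\end{thm}

\subsection*{Frequently used notations} \hfill
\begin{itemize}
\item $D(z,r)$ is a Euclidean disk, and $\rad(W,z)$ is the conformal radius of $W$ at $z$,
\item $\rho_G$ and $\dist_G$ are the hyperbolic density (curvature $-1$) and distance of an open set $G$, with distinct components at infinite distance,
\item $C$, and the constants implicit in $O(\cdot)$ and $\asymp$, depend only on $d$.
\end{itemize}

\section{Pulling back a disk along an orbit}\label{sec:pull}

\subsection{The punctured sphere}
Unless $f$ is a polynomial, we choose the coordinate so that $\infty$ is a repelling periodic point. Fix a set $S$ of critical points in $J(f)$ and $\delta_0>0$, and let $U=\bigcup_{c\in S}D(c,\delta_0)$. For $m\geq 1$, let $X$ be the union of the repelling cycles of period at most $m$ and the closure of
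\[\{f^k(c) \mid k\geq 1,\ c \text{ is a critical point not in } S\}.\]
Then $f(X)\subset X$, and $\infty\in X$ for large $m$. Let $\Omega=\EC\setminus X$ and $\Omega'=f^{-1}(\Omega)\subset\Omega$. The set $Z$ of critical points in $\Omega'$ is contained in $S$.

We write $\rho=\rho_\Omega$ and $\dist=\dist_\Omega$. We use $B(\cdot,r)$ for hyperbolic balls and neighbourhoods in $\Omega$, $\inj$ for the injectivity radius, and $\sigma(z)$ for the Euclidean distance from $z$ to $X$. By \cite{BP78},
\begin{equation}\label{E:BP}
\rho(z)\sigma(z)\asymp\iota(z):=\min\{1,\inj(z)\}.
\end{equation}
Repelling points are dense in $J(f)$. Hence, by comparison with a thrice punctured sphere, for fixed $x\in J(f)$ which remains in $\Omega$ and fixed $t>0$,
\begin{equation}\label{E:far}
\dist(x,\Omega\setminus D(x,t))\to\infty \quad\text{ as } m\to\infty .
\end{equation}
All statements below hold for large $m$, depending on $f$, $S$, $\delta_0$ and the parameters in the statement.

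\subsection{The cost of a slit}
\begin{lemma}\label{L:slit}
Let $y\in\Omega'\setminus U$, and let $W\subset\Omega$ be a simply connected domain containing $f(y)$. There is a simply connected domain $W'\ni y$, mapped univalently into $W$ by $f$, with
\[\log\frac{\rad(W,f(y))}{|f'(y)|\rad(W',y)}\leq C\sum_{c\in Z}\exp\big(-2\dist_{f^{-1}(W)}(y,c)\big).\]
\end{lemma}

\begin{proof}
Let $\psi:\D\to W$ be conformal with $\psi(0)=f(y)$. Continue the germ $g=f^{-1}\circ\psi$, $g(0)=y$, along the radii. The continuation stops only at points $a_i$, at most $2d-2$ in number, where $g$ tends to some $c_i\in Z$. Let $V$ be $\D$ minus the radial slits from the $a_i$ to $\partial\D$, and let $W'=g(V)$.

With $t_i=\dist_\D(0,a_i)$, the disk minus the $i$-th slit has conformal radius $1-e^{-2t_i}$. Now $-\log\rad(V,0)$ is the integral of $-\log|\zeta|$ against harmonic measure, and the harmonic measure on a slit increases when the other slits are deleted. Hence
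\[-\log\rad(V,0)\leq -\textstyle{\sum_i}\log(1-e^{-2t_i}).\]

By \eqref{E:far}, it remains to show that $\dist_{f^{-1}(W)}(y,c_i)\leq t_i+C$. The critical values in $W$ are far apart, again by \eqref{E:far}. Over the ball of radius $2$ in $W$ about one of them, $f$ is conformally a power map on each component. So the part of $g([0,a_i))$ over the concentric unit ball has bounded diameter in $f^{-1}(W)$. At distance $t\geq 1$ from all critical values, $g$ has hyperbolic derivative at most $\coth(t/2)=1+O(e^{-t})$, by the Schwarz lemma. The excess has bounded integral along a geodesic.
\end{proof}

The cost in Lemma~\ref{L:slit} is comparable to the effect that a puncture at $y$ has at the critical point.

\begin{lemma}\label{L:recip}
For distinct points $y,c$ of a hyperbolic open set $G$,
\[\exp(-2\dist_G(y,c))\leq 2\log\big(\rho_{G\setminus\{y\}}(c)/\rho_G(c)\big).\]
\end{lemma}

\begin{proof}
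Let $t=\dist_G(y,c)<\infty$. Lift to the universal cover, and remove only the lift of $y$ nearest to a lift of $c$. Comparison with the punctured disk shows that the ratio of the densities is at least $(\sinh u)/u\geq 1+u^2/6$, where $u=\log\coth(t/2)\geq 2e^{-t}$.
\end{proof}

\subsection{Rarely visited disks}
Along an orbit, the above effects telescope.

\begin{prop}\label{P:pull}
Fix $M\geq 0$. Let $y_0,\dots,y_n$ be an orbit in $\Omega\setminus U$, and let $r\leq\sigma(y_n)$. If $y_j\in D(y_n,r)$ for at most $M$ indices $j<n$, then the branch of $f^{-n}$ sending $y_n$ to $y_0$ is univalent on $D(y_n,r/8)$.
\end{prop}

\begin{proof}
Starting from $W_n=D(y_n,r)$, Lemma~\ref{L:slit} gives domains $W_k\ni y_k$ for $k=n-1,\dots,0$. Let $I=\{i\in[1,n]\mid y_{n-i}\in W_n\}$. As $\#I\leq M$, we may colour $0,\dots,n-1$ greedily with $M+1$ colours, so that $j$ and $k$ have different colours when $k-j\in I$.

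Let $G_k$ be $\Omega$ minus the points $y_j$ with $j<k$ of the colour of $k$. For such $j$ we have $f^{n-k}(y_j)=y_{n-(k-j)}\notin W_n$. Hence $f^{-1}(W_{k+1})\subset G_k$. By Lemmas~\ref{L:slit} and \ref{L:recip},
\[\log\frac{r}{|(f^n)'(y_0)|\rad(W_0,y_0)}\leq C\sum_{c\in Z}\sum_{k<n}\log\frac{\rho_{G_k\setminus\{y_k\}}(c)}{\rho_{G_k}(c)}.\]
Over one colour, the inner sum telescopes to $\log(\rho_G(c)/\rho(c))$, where $G$ is $\Omega$ minus some points outside $U$. This is at most $\log\coth(R/2)$, where $R=\dist(c,\Omega\setminus U)$. By \eqref{E:far}, the total is less than $\log 2$ for large $m$. So $f^n(W_0)$ has conformal radius at least $r/2$ at $y_n$, and the Koebe $1/4$-theorem applies.
\end{proof}

We often use the following consequence of the Koebe theorems. If $g$ is univalent on $D(y,r)$, omits a point $x$, and $t\leq r/2$, then
\begin{equation}\label{E:koebe}
|g'(y)|\leq 4|g(y)-x|/r,\qquad g(D(y,t))\subset D(g(y),4t|g'(y)|).
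\end{equation}
Note that inverse branches of $f^n$ defined in $\Omega$ omit $X$.

\section{Distortion of the hyperbolic metric}\label{sec:dist}
Let $\varphi=\log(f^*\rho/\rho)$ on $\Omega'$, and $\varphi=+\infty$ on $\Omega\setminus\Omega'$. Then $\varphi:\Omega\to[-\infty,+\infty]$ is continuous, and $\Delta\varphi=e^{2\varphi}-1$ on $\Omega'\setminus Z$, where $\Delta$ is the hyperbolic Laplacian. Define
\[\ell=\max\{-\varphi,0\},\qquad \lambda(z)=\sup_{B(z,100)}\ell,\qquad \theta(z)=\min\Big\{1,\sup_{B(z,10)}|\varphi|\Big\}.\]
A set is \textit{separated} if its points are at mutual distances greater than $1$. For $Y\subset\Omega$, let $\Theta(Y)$ be the supremum of $\sum\theta(z)$ over the separated subsets of $Y$. A family with at most $L$ points in each unit ball splits into $O(L)$ separated sets.

We first show that, away from $U$, the total contraction of $f$ is small.

\begin{lemma}\label{L:loss}
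Fix $\varepsilon>0$, and let $(z_k)$ be a family of points in $B(\Omega\setminus U,2)$.
\begin{itemize}
\item[(a)] If the family is separated, then $\sum\lambda(z_k)\leq\varepsilon$.
\item[(b)] If the numbers $\iota(z_k)$ are comparable within a factor $K$, and each disk $D(z,\sigma(z)/10)$ contains at most $M$ of the points, then $\sum\lambda(z_k)\leq CK^2M\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Call the components of $\{\inj<1/10\}$ \textit{thin}. They are cusps and collars, and each lies deep inside a round annulus which separates $X$. Since $J(f)$ is perfect, there is a small neighbourhood $U_2$ of $S$ which, for large $m$, is disjoint from $B(\Omega\setminus U,200)$ and from $B(T,1)$, for every thin $T$ meeting $B(\Omega\setminus U,200)$. Choose a smaller neighbourhood $U_1\Subset U_2$ of $S$ with $f(\partial U_1)\cap f(S)=\emptyset$.

On $\Omega\setminus Z$ we have $\Delta\ell\geq 1-e^{-2\ell}$. By the Schwarz lemma, $\ell(z)\leq\log\coth(t/2)$, where $t=\dist(f(z),f(Z))$. In particular $\ell(z)\to0$ as $z\to X$. So $\ell$, extended by $0$, is subharmonic on $\EC\setminus Z$. By \eqref{E:far} and the maximum principle, $\sup_{\EC\setminus U_1}\ell\to0$ as $m\to\infty$. Integrating the Laplacian of $\ell$ against a fixed smooth function which is $0$ on $U_1$ and $1$ off $U_2$, we obtain
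\begin{equation}\label{E:int}
\int_{\Omega\setminus U_2}\ell\,\rho^2\,dx\,dy\to0\quad\text{ as }m\to\infty.
\end{equation}
By the mean value inequality, this gives (a) and (b) for the points $z_k$ such that $B(z_k,100)$ is not contained in a thin component.

Let $T$ be a thin component meeting $B(\Omega\setminus U,2)$, and let $\Lambda_T=\sup_{\partial T}\ell$. By \eqref{E:int} and the mean value inequality, $\sum_T\Lambda_T\to0$. On $T$, the function $h=\sinh(\inj)$ is a multiple of $\cosh r$ in a collar, and of $e^{-r}$ in a cusp, where $r$ is the usual radial coordinate. Using $h\leq 1/4$, a direct calculation shows that $b=a(h-h^{3/2})$, $0<a\leq1$, satisfies
\[\Delta b\leq 2b-\tfrac32 ah^{3/2}\leq 1-e^{-2b}.\]
By comparison, $\ell\leq C\Lambda_T\,\iota$ on $T$. Hence $\lambda(z)\leq C\Lambda_T\,\iota(z)$ whenever $B(z,100)\subset T$.

The sum of $\iota$ over a separated subset of $T$ is bounded, which proves (a). For (b), assume $\iota(z_k)\in[t,Kt]$. The set $T\cap\{\iota\leq CKt\}$ has hyperbolic area $O(Kt)$, so by \eqref{E:BP} it contains $O(KM/t)$ of the points $z_k$.
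\end{proof}

The expansion of $f$ satisfies a Harnack inequality.

\begin{lemma}\label{L:harnack}
Let $p\in\Omega'$ with $\lambda(p)\leq 1/100$. The branch $g$ of $f^{-1}$ sending $f(p)$ to $p$ continues along every path of length at most $1$ from $f(p)$. Along these paths, for every $z$ with $\dist(z,p)\leq2$,
\[\log(g^*\rho/\rho)\leq 2\lambda(p)-\theta(z)/C.\]
In particular, $\theta(z)\leq C(|\varphi(p)|+\lambda(p))$.
\end{lemma}

\begin{proof}
Lifts of paths of length at most $50$ remain in $B(p,100)$, where $\varphi\geq-\lambda(p)$. So $g$ is defined on the ball $B_{50}$ of radius $50$ about $f(p)$ in the universal cover. The function $v=\varphi\circ g+2\lambda(p)$ satisfies $v\geq|\varphi\circ g|$ and $|\Delta v|=|1-e^{-2\varphi\circ g}|\leq Cv$. By Harnack's inequality, $\sup_{B_{20}}v\leq C\inf_{B_{20}}v$. If this supremum is at most $1/10$, then $g(B_{20})\supset B(p,12)\supset B(z,10)$. So in all cases $\theta(z)\leq10\sup_{B_{20}}v$, and the lemma follows.
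\end{proof}

\section{Creeping orbits}\label{sec:creep}

\begin{defi}
Given $s,\delta>0$, an orbit $x_0,\dots,x_q$ in $\Omega\setminus U$, $q\geq1$, is a \textbf{$\delta$-cycle} if
\[\dist(x_0,x_q)\leq\delta,\qquad \textstyle{\sum_{k<q}}\big(|\varphi(x_k)|+\lambda(x_k)\big)\leq\delta.\]
An orbit $x_0,\dots,x_n$ in $\Omega\setminus U$ is a \textbf{creeping segment} if it starts with a $\delta$-cycle $x_0,\dots,x_q$, and each $x_k$ with $k>q$ is within distance $s$ of some $x_j$ with $j<k$.
\end{defi}

\begin{prop}\label{P:creep}
For every small $\kappa>0$ there are $s,\delta\in(0,\kappa)$ such that, for large $m$, the union $Y$ of any two creeping segments satisfies $\Theta(Y)\leq\kappa$, and $f$ is injective on $B(Y,1/4)$.
\end{prop}

\subsection{Packings}
For a compact set $K\subset\Omega$ and $s>0$, let $\MP_s(K)$ be the maximum of $\sum_i\log(r_i/s)$ over the finite families of centres $p_i\in K$ and radii $r_i\in(0,100s]$ satisfying $\dist(p_i,p_j)\geq r_i+r_j$ for $i\neq j$. In an optimal family $r_i\geq s$, so a ball of bounded radius contains $O(s^{-2})$ centres.

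For a $\delta$-cycle, let $Q=\overline{B}(x_0,1)$. By Lemma~\ref{L:harnack}, $f^k(Q)$ lies between the balls of radii $1\pm C\delta$ about $x_k$, for $k\leq q$. In particular, $f^q(Q)$ and $Q$ are at Hausdorff distance $O(\delta)$.

Fix two creeping segments. Call $Y$ a \textit{stage} if it consists of the sets $f^k(Q)$, $0\leq k<q$, for both segments, together with an initial part of each segment. By Lemma~\ref{L:harnack}, the smallest stage satisfies $\Theta\leq C\delta$. Every point of a stage is joined to one of the sets $f^k(Q)$ by an $s$-chain in $Y$. It is therefore the start of an $s$-chain in $Y$ which reaches distance $1/3$.

\begin{lemma}\label{L:A}
Let $Y\subset\Omega'$ be a stage such that $f$ is injective on $B(Y,1/5)$. Then, with $\varepsilon$ as in Lemma~\ref{L:loss},
\[\Theta(Y)\leq C(s+\delta/s^2+\varepsilon/s).\]
\end{lemma}

\begin{proof}
Take an optimal family for $\MP_s(Y)$. All $r_i\leq30s$. Otherwise, we could replace $(p_i,r_i)$ by at least $(r_i/s-3)/5$ centres of radius $2s$ along a chain from $p_i$, which increases the sum. Also, every point of $Y$ is within $32s$ of a centre, since otherwise we could add a centre of radius $2s$. Hence $B(z,1/2)$ contains at least $1/(Cs)$ centres, for each $z\in Y$.

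Fix a separated subset of $Y$. If $p_i\in B(z,1/2)$ for a point $z$ of this subset, let $e_i=\exp(\theta(z)/C-2\lambda(p_i))$, with $C\geq10$ as in Lemma~\ref{L:harnack}. Otherwise let $e_i=\exp(-2\lambda(p_i))$.

If $\dist(f(p_i),f(p_j))\leq200s$, lift a shortest geodesic between these points starting at $p_i$. By injectivity the lift ends at $p_j$. So $\dist(f(p_i),f(p_j))\geq e_i\dist(p_i,p_j)$ by Lemma~\ref{L:harnack}, and likewise with $e_j$. Thus the centres $f(p_i)$ with radii $e_ir_i$ are admissible for $f(Y)$. By Lemma~\ref{L:loss}-(a),
\[\MP_s(f(Y))\geq\MP_s(Y)+\Theta(Y)/(Cs)-C\varepsilon/s^2.\]

On the other hand, $f(Y)$ is contained in the union of $Y$, two points, and the two sets $f^q(Q)$. In an optimal family for $f(Y)$, discard those two points, and move the $O(s^{-2})$ centres in $f^q(Q)$ into $Q$, reducing their radii by $O(\delta)$. This gives $\MP_s(f(Y))\leq\MP_s(Y)+C+C\delta/s^3$.
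\end{proof}

\begin{lemma}\label{L:B}
If $\kappa$ is small enough and a stage $Y$ satisfies $\Theta(Y)\leq\kappa$, then $f$ is injective on $B(Y,1/4)$.
\end{lemma}

\begin{proof}
Let $N=\overline{B}(Y,1/2)$ and $s_0=10^{-6}$, and take an optimal family for $\MP_{s_0}(N)$. Every point of $Y$ lies in $f(Y)$, except for the points in the two balls $Q$, which are $O(\delta)$-close to $f(Y)$. So each centre $p_i$ has a preimage within distance $O(\theta_i+\delta_i)$ of a point $p_i'\in N$. Here $\theta_i$ is the value of $\theta$ at a point of $Y$ within distance $1$ of $p_i'$, and $\delta_i=\delta$ for boundedly many $i$ and is zero otherwise. We have $\sum(\theta_i+\delta_i)=O(\kappa)$.

Near $p_i'$, $f$ expands lengths by at most $e^{\theta_i}$. Therefore the centres $p_i'$ with radii $r_i-C(\theta_i+\delta_i)$ are admissible for $N$, and their sum is at least $\MP_{s_0}(N)-O(\kappa)$.

Suppose that $z,z'\in B(Y,1/3)$ satisfy $f(z)=f(z')$ and $\dist(z,z')\geq1/100$. For the centres $p_i\in B(f(z),1/400)$, we may take $p_i'$ to be the preimage near $z$. Then no $p_i'$ lies in $B(z',1/1000)$. Adding the centre $z'$ with radius $2s_0$ gains $\log2$, which contradicts maximality. So there is no such pair.

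It follows that the set $\Sigma$ of $z\in B(Y,1/4)$, for which there is $z'\neq z$ with $f(z')=f(z)$ and $\dist(z,z')\leq1/100$, is open and closed in $B(Y,1/4)$. Every component of $B(Y,1/4)$ contains a point $x_k$, $k<q$, of one of the $\delta$-cycles. It remains to show that $x_k\notin\Sigma$.

Let $v_k$ be the hyperbolic area of $B(x_k,1)$. By the Bishop--Gromov comparison, $v_{k+1}\leq e^{C\theta(x_k)}v_k$ and $v_q\geq e^{-C\delta}v_0$. If $x_k\in\Sigma$, then $B(x_k,1)$ covers $B(x_{k+1},1/2)$ twice, and the first inequality improves by a definite factor. As $\sum_{k<q}\theta(x_k)=O(\delta)$, this is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:creep}]
Choose $s$, and then $\delta$ and $\varepsilon$, so that $C\delta$ and the bound in Lemma~\ref{L:A} are less than $\kappa$. Start from the smallest stage, and add the points of the two segments one at a time. If a stage has $\Theta\leq\kappa$, then $f$ is injective on its $1/4$-neighbourhood by Lemma~\ref{L:B}. The next stage is within distance $s$ of it, so Lemma~\ref{L:A} applies and gives $\Theta\leq\kappa$ again.
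\end{proof}

\section{Limit sets for rational functions}\label{sec:rat}
Fix $\kappa$ small enough for Proposition~\ref{P:creep} and Section~\ref{sec:poly}, and the corresponding $s$ and $\delta$. Let
\[\eta=s/3,\qquad r_0=\eta/16,\qquad r_1=r_0/256,\qquad \eta'=\min\{\delta/10,r_1/8\}.\]

\subsection{Decomposition of an orbit}
Let $(y_n)_{n\geq0}$ be an orbit in $\Omega\setminus U$, and write $\sigma_n=\sigma(y_n)$. A time $n$ is \textbf{regular} if the branch of $f^{-n}$ sending $y_n$ to $y_0$ is univalent on $D(y_n,r_1\sigma_n)$. It is \textbf{good} if the same holds with $r_0$ in place of $r_1$.

\begin{prop}\label{P:decomp}
One of the following holds.
\begin{itemize}
\item[(i)] There is $a$ such that $y_a,\dots,y_n$ is a creeping segment for all large $n$.
\item[(ii)] There are infinitely many regular times, and the other times are covered by disjoint intervals $[a,n)$ such that $y_a,\dots,y_{n-1}$ is a creeping segment, and both $n$ and the times of its initial $\delta$-cycle are regular.
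\end{itemize}
\end{prop}

\begin{proof}
The time $0$ is good. Given a good time $i$, we look for the next one. Let $M$ be a large constant depending on $\eta'$. Let $b\leq\infty$ be maximal such that, for each $k\in[i,b]$, the disk $D(y_k,\sigma_k/2)$ contains $y_j$ for at most $M$ indices $j\in[i,k)$. For $k\in[i,b]$ let
\[N_k=|(f^{k-i})'(y_i)|\,\sigma_i/\sigma_k.\]
By Proposition~\ref{P:pull} and \eqref{E:koebe}, $D(y_k,\sigma_k/16)$ pulls back univalently to time $i$, $N_k\geq1/64$, and $k$ is regular. If $N_k\geq4$ for some $k$, then $k$ is good, and we restart at $k$. If $b=\infty$, all later times are regular. So assume that $b<\infty$ and that $N_k<4$ on $[i,b]$.

Let $S_k=\sum_{i\leq j<k}\varphi(y_j)$. By \eqref{E:BP},
\[S_k=\log(\iota(y_k)/\iota(y_i))+O(1).\]
By Lemma~\ref{L:loss}-(b), the sum of $\lambda(y_k)$ over the times at which $S_k$ lies in a given interval of length $6$ is $O(M\varepsilon)$. We may assume this is less than $\delta/10$. As $S_k-S_{k+1}\leq\lambda(y_k)$, the sequence $S_k$ never drops by more than $1$ on $[i,b]$.

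More than $M$ of the points $y_i,\dots,y_b$ lie in $D(y_{b+1},\sigma_{b+1}/2)$, and the corresponding $S_k$ lie in an interval of bounded length. By the pigeonhole principle there are $a<j$ in $[i,b]$ with
\[|y_a-y_j|\leq\eta'\sigma_j,\qquad|S_a-S_j|\leq\eta'.\]
Then $|S_k-S_a|\leq2$ on $[a,j]$. Hence $\sum_{a\leq k<j}\lambda(y_k)\leq\delta/10$ and $\sum_{a\leq k<j}|\varphi(y_k)|\leq\eta'+\delta/5$. So $y_a,\dots,y_j$ is a $\delta$-cycle.

Let $n>j$ be the first time such that $D(y_n,\eta\sigma_n)$ contains none of $y_a,\dots,y_{n-1}$. If there is none, (i) holds. Otherwise, $y_a,\dots,y_{n-1}$ is a creeping segment. By Proposition~\ref{P:pull}, the branch $g$ of $f^{-(n-j)}$ sending $y_n$ to $y_j$ is univalent on $D(y_n,\eta\sigma_n/8)$. It omits $y_a$, because $f^{n-j}(y_a)$ is one of $y_a,\dots,y_{n-1}$. By \eqref{E:koebe},
\[g(D(y_n,r_0\sigma_n))\subset D(y_j,8\eta'\sigma_j)\subset D(y_j,r_1\sigma_j).\]
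As $j$ is regular, $n$ is good, and we restart at $n$.
\end{proof}

\subsection{The exceptional set}
A point $z\in J(f)$ is \textit{conical} if, for infinitely many $n$, the branch of $f^{-n}$ sending $f^n(z)$ to $z$ is univalent on a spherical disk about $f^n(z)$ of fixed radius. It is classical that conical points without a dense orbit in $\EC$ form a null set \cite{Lyu83}. Indeed, the points of $J(f)$ whose orbits avoid a given disk form a closed, nowhere dense, forward invariant set, and by the Koebe theorem a conical point is not a density point of such a set.

For each $S$, and each $\delta_0$ of the form $1/k$, fix a large $m$. Let $\mathcal T$ be the union of all creeping segments, and let $E$ be the set of points of $J(f)$ whose orbits lie in $B(\mathcal T,1/4)$. By Proposition~\ref{P:creep}, $f$ is injective on $E$. By Theorem~\ref{thm:lim}, almost every point of $E$ is recurrent.

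Thus, apart from a null set, every $z\in J(f)$ which is not eventually recurrent has no conical iterate, and no iterate in any of the countably many sets $E$. \textit{We fix such a point $z$ for the rest of the paper.}

\subsection{Proof of Theorem~\ref{thm:rat}}
Let $A=\omega(z)$, and let $S$ be the set of critical points in $J(f)\setminus A$. Choose $\delta_0$, and replace $z$ by an iterate, so that its orbit $(y_n)$ avoids $U$. Let $P\subset A$ be the closure of $\{f^k(c)\mid k\geq1,\ c\in A\text{ is critical}\}$.

A critical orbit in the Fatou set accumulates on $J(f)$ at most at a parabolic cycle. So $X\cap J(f)$ is the union of $P$ and finitely many repelling or parabolic cycles. Since $z$ is not eventually recurrent, its orbit lies in $\Omega$. As it does not land in $E$, it satisfies Proposition~\ref{P:decomp}-(ii).

\begin{lemma}\label{L:reg}
As $n\to\infty$ through regular times, $y_n$ accumulates only on $P$.
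\end{lemma}

\begin{proof}
Let $x$ be such an accumulation point. If $x\in\Omega$, then $z$ is conical. Suppose that $x\in X\setminus P$. Then $x$ is a repelling or parabolic periodic point, isolated in $X\cap J(f)$.

For a regular $n$ with $y_n$ near $x$, follow $y_n$ under the return map of $x$ until it leaves a small fixed neighbourhood of $x$. The exit point lies in a fixed compact subset of $J(f)\setminus X$. By the linearising or repelling Fatou coordinate, a disk of fixed radius about it pulls back univalently to time $n$. By \eqref{E:koebe}, a smaller fixed disk pulls back into $D(y_n,r_1\sigma_n)$. Again $z$ is conical.
\end{proof}

In particular $P\neq\emptyset$, so $A$ contains a critical point. By Lemma~\ref{L:reg}, every point of $A\cap\Omega$ is a limit of points in creeping segments. As $\theta$ is lower semi-continuous, $\theta\leq\kappa$ at such a point, so it is not critical. Hence every critical point $c\in A$ lies in $P$, that is, in the closure of the orbit of $f(c')$ for some critical point $c'\in A$. Repeating this, we reach a critical point lying in the closure of the orbit of its own image. That point is recurrent, and its limit set contains $c$. Therefore
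\begin{equation}\label{E:core}
\emptyset\neq P=\bigcup\{\omega(c)\mid c\text{ is a recurrent critical point in }A\}.
\end{equation}
This proves the first statement of Theorem~\ref{thm:rat}. The second follows, since every attractor contains $\omega(c)$ for some critical point $c$. \qed

\section{Limit sets for polynomials}\label{sec:poly}
Now let $f$ be a polynomial. We shall prove that $A\subset X$. Then $A\setminus P$ is a finite union of cycles which are isolated in $A$. An $\omega$-limit set has no non-empty proper subset which is open, closed and forward invariant. Hence $A=P$, and Theorem~\ref{thm:poly} follows from \eqref{E:core}.

\subsection{A limit of creeping segments}
Suppose that there is $w\in A\cap\Omega$. By Lemma~\ref{L:reg}, among the creeping segments of Proposition~\ref{P:decomp}-(ii) there are $Y_i$, starting at times $a_i\to\infty$, which pass arbitrarily close to $w$. We may assume that they converge in the Hausdorff topology. Let $Y\subset A$ be the part of the limit in $\Omega$, and let $N=B(Y,1/5)$.

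By Proposition~\ref{P:creep}, $\Theta(Y)\leq\kappa$ and $f$ is injective on $N$. In particular $f(Y)\subset\Omega$. By Lemma~\ref{L:reg}, the first point of $Y_i$ and the image of its last point tend to $X$. Hence $f(Y)=Y$. Together with injectivity, this gives
\begin{equation}\label{E:distY}
|\log(\dist(f(u),Y)/\dist(u,Y))|\leq\theta(y)
\end{equation}
whenever $0<\dist(u,Y)\leq1/10$, where $y\in Y$ is nearest to $u$.

Let $r=1/100$. We take $\tau$ to be a small constant, $\xi=\tau^5$, and $\kappa$ much smaller than $\xi^3$.

\begin{lemma}\label{L:return}
If $\dist(u,y)\leq r$ for some $y\in Y$, there is a least $n=n(u)\geq1$ with $\dist(u,f^n(u))\leq2\xi$. For $k\leq2n$, the map $f^k$ distorts lengths in $B(y,5)$ by a factor at most $e^{\xi}$.
\end{lemma}

\begin{proof}
Let $u_k=f^k(u)$. As long as $u_0,\dots,u_{k-1}$ are at mutual distances at least $\xi$, induction shows that $f^j(y)$ remains within $2r$ of $u_j$, and that $\sum_{j<k}\theta(f^j(y))\leq C\kappa/\xi^2$, which is much smaller than $\xi$. This cannot last for ever. Otherwise all iterates of $f$ map $B(y,5)$ into $\Omega$, contradicting $y\in J(f)$.

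At the first failure, $\dist(u_j,u_k)<\xi$ for some $j<k$. Lifting a shortest geodesic $j$ times and using injectivity on $N$, we get $\dist(u_0,u_{k-j})\leq2\xi$. So $n$ exists, and $u_0,\dots,u_{n-1}$ are at mutual distances at least $\xi$. The next $n$ points shadow these, so the same estimate holds up to time $2n$.
\end{proof}

In the universal cover, the maps $f^k$ in Lemma~\ref{L:return} are $O(\xi)$-close to isometries on $B(y,3)$, in the $C^1$ sense.

Call $u$ a \textit{marked point} if it is the midpoint of a given geodesic segment of length $r+O(\xi)$, from a \textit{foot} $y$ with $\dist(y,Y)=O(\xi)$ to a \textit{head} $p$ with $\dist(p,Y)\geq r-O(\xi)$. By \eqref{E:distY}, the above maps $f^k$ send marked points, with their segments, to marked points, up to errors $O(\xi)$.

Let $u$ and $u'$ be marked points at a small distance $t$, and lift them to the universal cover at that distance. Both $\dist(u',y)$ and $\dist(u',p)$ are at least $r/2-O(\xi)$. The foot $y'$ of $u'$ satisfies $\dist(y',p)\geq r-O(\xi)$ and $\dist(y',u)\leq r/2+t+O(\xi)$. It follows that
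\begin{equation}\label{E:marked}
\begin{gathered}
\dist(y,y')=O(\sqrt{t+\xi}),\text{ and}\\
\text{the component of the vector from $u$ to $u'$ along $[y,p]$ is } O(t^2+\xi).
\end{gathered}
\end{equation}

\subsection{An almost invariant curve}
\begin{lemma}\label{L:curve}
There are $n\geq1$ and a Jordan curve $\gamma\subset\Omega$, at distance at least $r/4$ from $Y$ and surrounding a point of $Y$, such that $f^k(\gamma)\subset N$ for $k\leq n$, and $f^n(\gamma)$ is homotopic to $\gamma$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $W$ be a locally finite union of balls in general position, with radii in $[r,r+\xi]$, whose centres form a $\xi$-dense subset of $Y$. Then $\partial W\cap\Omega$ is a properly embedded one-manifold. Let $\Gamma$ be a component of it which bounds the unbounded component of $\Omega\setminus\overline W$. It exists because the basin of infinity minus $X$ is connected, and accumulates on $Y$.

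Each $p\in\Gamma$ is the head of a marked point $u(p)$, whose foot is the centre of a ball with $p$ on its boundary. Also, $p$ is joined to $\infty$ in $\Omega\setminus W$.

\smallskip
{\em Case 1: $\inj(p)<r/100$ for some $p\in\Gamma$.}
Then the ball $B(u(p),1)$ lies in a cusp or collar. Let $\gamma$ be the parallel circle through $u(p)$, which has length less than $r/10$. The segment of $u(p)$ is almost minimising, so $\gamma$ separates its foot from its head, and hence surrounds its foot. For $n=n(u(p))$, the curve $f^n(\gamma)$ is a short essential Jordan curve passing within $2\xi$ of $u(p)$. It is therefore homotopic to $\gamma$.

\smallskip
From now on assume that $\inj\geq r/100$ on $\Gamma$. Let $q$ be the minimum of $n(u(p))$ over $p\in\Gamma$, and let $F=f^q$. Lemma~\ref{L:return} controls $f^k$, $k\leq q$, near every point of $\Gamma$. Define the continuous function
\[\disp(p)=\max\{\dist(x,F(x))\mid x\in\overline B(p,2r)\},\qquad p\in\Gamma.\]
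By \eqref{E:marked}, $\disp(p)=O(\sqrt\xi)<\tau$ at a point where the minimum $q$ is attained.

\smallskip
{\em Case 2: $\disp(p)=\tau$ for some $p\in\Gamma$.}
Let $u=u(p)$, with foot $y$, and let $u_k=f^k(u)$, $n=n(u)\geq q$ and $t=\dist(u,u_q)$. By \eqref{E:marked}, $\tau^2/C\leq t\leq\tau$, and the geodesic from $u$ to $u_q$ is almost perpendicular to $[y,p]$. As $f^k$ is conformal and almost isometric, for each $k<n$ the geodesic from $u_k$ to $u_{k+q}$ has length close to $t$. It is almost perpendicular to the segment of $u_k$, with the foot always on the same side.

Follow these geodesics for $k=0,q,2q,\dots$ modulo $n$. Whenever $k+q\geq n$, join $u_{k+q}$ to $u_{k+q-n}$ by an arc of length at most $3\xi$, which is much less than $t$. We obtain a closed curve $\gamma'$ through $u$, all of whose points are at distance $r/2+O(\tau)$ from $Y$.

This curve meets $[y,p]$ only within $O(\tau)$ of $u$. By \eqref{E:marked}, within distance $\sqrt\tau$ of $u$ all its strands move almost perpendicularly to $[y,p]$, in the same direction. So its intersection number with $[y,p]$ is not zero. Its winding number about $p$ is zero, hence its winding number about $y$ is not. Thus $\gamma'$ contains a Jordan curve $\gamma$ surrounding $y$.

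By \eqref{E:marked}, $f^n$ moves each point of $\gamma$ by $O(\sqrt\xi)$. The injectivity radius along $\gamma$ is at least $r/200$, because the maps $f^k$ are injective and almost isometric near $u$. This gives the homotopy.

\smallskip
{\em Case 3: $\disp<\tau$ on $\Gamma$, and $\Gamma$ is compact.}
We take $\gamma=\Gamma$ and $n=q$.

\smallskip
{\em Case 4: $\disp<\tau$ on $\Gamma$, and $\Gamma$ is not compact.}
We show that this does not occur. By \eqref{E:BP}, the feet $y\in Y$ of the points $u(p)$ satisfy
\begin{equation}\label{E:small}
|F(y)-y|\leq C\tau\sigma(y).
\end{equation}
Let $\beta\in X$ be an accumulation point of $\Gamma$. There are such feet $y$ arbitrarily close to $\beta$. So $\beta\in J(f)$ is a fixed point of $F$, with multiplier $\mu$ satisfying $|\mu|\geq1$.

Suppose first that $|\mu|=1$ and $\mu\neq1$. As $y\to\beta$, any fixed number of iterates of $F$ act near $y$ as rotations about $\beta$, up to errors $o(|y-\beta|)$. By \eqref{E:small}, $|\mu-1|\,|y-\beta|\leq C\tau\sigma(y)$. So a fixed number of the points $F^j(y)\in Y$ are $C\tau\sigma(y)$-dense in the circle about $\beta$ through $y$.

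These points satisfy $\sigma(F^j(y))\geq\sigma(y)/2$. Indeed, choose $j'$ with $|\mu^{j+j'}-1|\leq|\mu-1|$. A point of $X$ closer to $F^j(y)$ would be mapped by $F^{j'}$ to a point of $X$ in $D(y,\sigma(y))$. Therefore the circle lies in $B(Y,C\tau)$. But $\Gamma$ crosses every small circle about $\beta$, a contradiction.

Suppose now that $|\mu|>1$ or $\mu=1$, and let $h$ be the local inverse of $F$ at $\beta$. For a suitable $c_0>0$, fix a foot $y$ so close to $\beta$ that all iterates of $h$ are defined on
\[V=D(y,t),\qquad t=\min\{\sigma(y),c_0|y-\beta|\},\]
and $|h(y)-y|\leq C\tau t$. When $\mu=1$, we use here that $y\in J(f)$ lies well inside a repelling petal, and that $|h(y)-y|=o(|y-\beta|)$.

For $x\in D(y,\tau t)$, let $(x_{-k})_{k\geq0}$ be the backward $f$-orbit of $x$ determined by $h$. The corresponding inverse branches map $V$ into $\Omega$. So $\dist(x_{-k},x_{-k-q})\leq C\tau$ for all $k$, by the Schwarz lemma. Moreover, $x_{-k}$ is within $C\tau$ of $f^{q-k}(y)\in Y$ for $1\leq k\leq q$.

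For large $i$, the segment $Y_i$ contains a point $x=y_{n_i}\in D(y,\tau t)$. We claim that $y_{n_i-k}=x_{-k}$ for $k\leq n_i-a_i$. Indeed, if this holds for the indices less than $k$, the two estimates above place $x_{-k}$ in $B(Y_i,1/4)$. There $f$ is injective, which gives the claim for $k$.

Hence $V$ pulls back univalently from time $n_i$ to the regular time $a_i$. By \eqref{E:koebe}, a disk of fixed radius about $y_{n_i}$ pulls back univalently to $z$. So $z$ is conical, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poly}}
Let $\gamma$ and $n$ be as in Lemma~\ref{L:curve}, and let $V$ be the bounded domain enclosed by $\gamma$. The polynomial $f^n$ is injective on $\gamma$, and hence univalent on $V$. Because $f^n(\gamma)$ is homotopic to $\gamma$ in $\Omega$, we have $X\cap f^n(V)=X\cap V$. Thus $f^n(X\cap V)\subset X\cap V$.

For large $i$, $V$ contains a point of $Y_i$. That point is joined to the initial $\delta$-cycle of $Y_i$ by an $s$-chain in $Y_i$, which cannot cross $\gamma$. So $V$ contains points $y_k$ with arbitrarily large regular times $k$. By Lemma~\ref{L:reg} and \eqref{E:core}, $V$ meets $\omega(c)$ for some recurrent critical point $c\in A$.

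As $\omega(c)\subset X$ is disjoint from $\gamma$, the set $K=\omega(c)\cap V$ is open and closed in $\omega(c)$, and $f^n(K)\subset K$. The orbit of $c$ enters $K$, so $\omega(c)\subset\bigcup_{k<n}f^k(K)$. Since $c\in\omega(c)$, the map $f^n$ has a critical point in $K\subset V$. This contradicts univalence. Hence $A\cap\Omega=\emptyset$, and the proof is complete. \qed

\end{document}
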